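\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\mB}{\mathbb{B}}
\newcommand{\mH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Sharp inequalities for the Folland--Stein operators and the Kohn Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The best constant in the Sobolev inequality for the sub-Laplacian of the Heisenberg group was found by Jerison and Lee. Frank and Lieb extended their result to the Hardy--Littlewood--Sobolev inequality, whose kernel on the complex sphere is a power of $|1-\la z,w\ra|$.

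Here the holomorphic and antiholomorphic factors of this kernel are given independent exponents. For the resulting complex kernels $(1-\la z,w\ra)^{-a}(1-\la w,z\ra)^{-b}$, $a,b\geq0$, we determine the best constant and all extremals. This yields the sharp Sobolev inequality for every positive Folland--Stein operator, and for the Kohn Laplacian on forms. It also shows that the ground state travelling waves of the cubic Schr\"odinger equation on the Heisenberg group are explicit, unique up to symmetries and nondegenerate at every speed in $(-1,1)$. The proof combines Fischer duality with a Hermitian splitting of the Frank--Lieb second variation.
\end{abstract}

\section{Introduction}
Analysis on the Heisenberg group $\mH^n$ is governed by the family of operators
\begin{align*}
\cL_\alpha=-\frac12\sum_{l=1}^n(Z_l\bar Z_l+\bar Z_lZ_l)+i\alpha T
\end{align*}
of Folland and Stein \cite{FS}. For $|\alpha|<n$ they are positive and satisfy a Sobolev inequality. Three instances are of particular interest:
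\begin{itemize}
\item the sub-Laplacian $\cL_0$, which underlies the CR Yamabe problem,
\item the Kohn Laplacian on $(0,r)$-forms, which acts on each component as $\cL_{n-2r}$,
\item the operator $\cL_\alpha$ on $\mH^1$, which describes Schr\"odinger waves travelling with speed $\alpha$.
\end{itemize}
In the first case the best constant and the extremals are due to Jerison and Lee \cite{JL}. Frank and Lieb \cite{FL} then proved the sharp Hardy--Littlewood--Sobolev inequality on $\mH^n$, the counterpart of Lieb's Euclidean theorem \cite{Li}, as conjectured in \cite{BFM}. A shorter proof is given in \cite{HY} and a quaternionic version in \cite{CLZ}. All these results concern positive kernels, so that one may work with nonnegative functions.

For $\alpha\neq0$ the fundamental solution of $\cL_\alpha$ is complex valued, and discarding its phase loses the best constant. The closest earlier work is that of Gassot \cite{Ga} on $\mH^1$. She constructed radial ground states for all speeds $|\alpha|<1$. For $\alpha$ close to $1$ she proved that they are unique up to symmetries, by perturbing from an explicit limiting profile. To our knowledge the best constant has not been determined for any $\alpha\neq0$, and uniqueness at a general speed has remained open. We solve both problems, in all dimensions and without any symmetry assumption. We show that
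\begin{align}
\label{intro}
\int_{\mH^n}\bar u\,\cL_\alpha u\;\geq\;(n^2-\alpha^2)\,\frac{\pi}{(4^nn!)^{1/(n+1)}}\,\|u\|_{2+2/n}^2,\qquad|\alpha|<n,
\end{align}
with equality exactly for the multiples, translates and dilates of
\begin{align*}
(1+|z|^2-it)^{-\frac{n+\alpha}2}(1+|z|^2+it)^{-\frac{n-\alpha}2}.
\end{align*}

We proceed in two stages. The main result, Theorem \ref{main}, is a sharp inequality for a two-parameter family of kernels on the complex sphere. The Cayley transform then carries it to the Heisenberg group, giving Theorems \ref{HLS}, \ref{Sob} and \ref{waves}.

The general scheme is that of Frank and Lieb: balance a maximizer as Hersch \cite{He} did, and test its second variation with linear functions. Their real test functions, which keep the phase of the maximizer fixed, are replaced here by complex ones. This step resembles the way De Bie, Sommen and Wutzig \cite{DSW} obtain reproducing kernels in Hermitian Clifford analysis. They split the vector variable and the Dirac operator into two conjugate halves, let these act on both sides of a scalar kernel, and evaluate the outcome through the Fischer inner product. We let the two halves $z$ and $\bar z$ act on both sides of our kernel with \emph{different weights}. Each half lowers one of the two exponents, and for the right weights the resulting kernel is positive definite modulo constants.

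Table \ref{table} compares the different cases. Section \ref{sec:2} collects the tools from complex harmonic analysis. The inequality on the sphere is proved in Section \ref{sec:3}, and Section \ref{sec:4} is devoted to the Heisenberg group.

\section{Preliminaries}
\label{sec:2}
\subsection{Complex harmonic analysis}
Let $m\geq1$. On $\mC^m$ we put $\la z,w\ra=\sum_lz_l\bar w_l$. We write $\mB$ for the open unit ball, $\mS$ for the unit sphere and $\sigma$ for the invariant probability measure on $\mS$. Functions take values in a fixed finite-dimensional complex Hilbert space $E$, and
\begin{align*}
\la f,g\ra_\mS=\int_\mS f(z)^\dagger g(z)\,d\sigma(z).
\end{align*}
The space of harmonic polynomials of degree $j$ in $z$ and degree $k$ in $\bar z$ is denoted by $\cH_{j,k}$. These spaces decompose $L^2(\mS)$ orthogonally \cite[Chapter 12]{Ru}. The component of $f\in L^1(\mS)$ in $\cH_{j,k}$ is written $f_{j,k}$. We use the Pochhammer symbol $(x)_j=x(x+1)\cdots(x+j-1)$.

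For a polynomial $P$ in $w$ and $\bar w$, let $\G[P]=\pi^{-m}\int_{\mC^m}Pe^{-|w|^2}dw$. If $P$ and $Q$ are holomorphic, then $\G[\bar PQ]$ is their Fischer inner product. Integration by parts gives the Fischer duality
\begin{align}
\label{duality}
\G[\bar w_lP]=\G[\partial_{w_l}P],\qquad\G[w_lP]=\G[\partial_{\bar w_l}P].
\end{align}
In polar coordinates, $\G[P]$ is a positive multiple of $\int_\mS P\,d\sigma$ for homogeneous $P$. In degree $2d$ the factor is $(m)_d$. If $P$ is harmonic, then $\G[P]=P(0)$.

\begin{lemma}
\label{moments}
Let $H\in\cH_{j,k}$ and $z\in\mS$. If $r=j+\ell$ and $s=k+\ell$ for an integer $\ell\geq0$, then
\begin{align*}
\int_\mS\la z,w\ra^r\la w,z\ra^sH(w)\,d\sigma(w)=\frac{r!\,s!}{\ell!\,(m)_{j+k+\ell}}\,H(z).
\end{align*}
For all other integers $r,s\geq0$ the integral is zero.
\end{lemma}
\begin{proof}
Put $D=\sum_lz_l\partial_{w_l}$ and $\bar D=\sum_l\bar z_l\partial_{\bar w_l}$, so that $D\la w,z\ra=1$. Using (\ref{duality}), the Leibniz rule and (\ref{duality}) again, we find
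\begin{align*}
\G\big[\la z,w\ra^r\la w,z\ra^sH\big]=\G\big[D^r(\la w,z\ra^sH)\big]
=\sum_{\ell=0}^{\min(r,s)}\binom r\ell\frac{s!}{(s-\ell)!}\,\G\big[\bar D^{s-\ell}D^{r-\ell}H\big].
\end{align*}
The polynomial $\bar D^{s-\ell}D^{r-\ell}H$ is harmonic. Its value at the origin is $j!\,k!\,H(z)$ if $r-\ell=j$ and $s-\ell=k$, and zero otherwise. Passing from $\G$ to $\sigma$ gives the claim.
\end{proof}

\subsection{M\"obius transformations}
For $\zeta\in\mB$, let $\gamma_\zeta$ be the holomorphic involution of $\mB$ that exchanges $0$ and $\zeta$, and put
\begin{align*}
J_\zeta(z)=\frac{\sqrt{1-|\zeta|^2}}{1-\la z,\zeta\ra}.
\end{align*}
By \cite[Theorems 2.2.2 and 3.3.8]{Ru}, the Jacobian of $\gamma_\zeta$ on $\mS$ is $|J_\zeta|^{2m}$, and on the closed ball
\begin{align}
\label{mobius}
1-\la\gamma_\zeta z,\gamma_\zeta w\ra=J_\zeta(z)\,(1-\la z,w\ra)\,\overline{J_\zeta(w)}.
\end{align}
Taking $w=0$ shows that $J_\zeta(\gamma_\zeta z)=1/J_\zeta(z)$.

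All powers in this paper are principal values. The principal logarithms of the factors in (\ref{mobius}) add up correctly. Indeed, they do so for $z=w\in\mB$, and they are continuous on the connected set $\mB\times\mB$ and up to the boundary away from the diagonal.

The next lemma is Hersch's argument, see also \cite{FL}.
\begin{lemma}
\label{hersch}
For every probability density $\rho$ on $\mS$ there is a $\zeta\in\mB$ with $\int_\mS\gamma_\zeta(z)\rho(z)\,d\sigma(z)=0$.
\end{lemma}
\begin{proof}
If $\zeta\to\zeta_0\in\mS$, then $\gamma_\zeta(z)\to\zeta_0$ for all $z\neq\zeta_0$. The integral therefore extends to a continuous map of the closed ball that is the identity on $\mS$. By Brouwer's theorem it has a zero.
\end{proof}

\subsection{Integral operators}
\begin{lemma}
\label{young}
Let $0<s<m$, $p=\frac{2m}{2m-s}$ and $q=\frac{2m}s$. Let $\kappa(z,w)$ be continuous off the diagonal of $\mS\times\mS$, with $|\kappa(z,w)|\leq M|1-\la z,w\ra|^{-s}$.
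\begin{enumerate}
\item The operator with kernel $\kappa$ maps $L^p$ to $L^q$, with norm at most $C(m,s)M$.
\item It is compact from $L^p$ to $L^p$.
\item If $|1-\la z,w\ra|^s\kappa(z,w)\to0$ uniformly as $|z-w|\to0$, it is compact from $L^p$ to $L^q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $\{w:|1-\la z,w\ra|<\varepsilon\}$ has measure $O(\varepsilon^m)$ by \cite[Proposition 5.1.4]{Ru}. So $\kappa$ is uniformly in weak $L^{m/s}$ in each variable, and the first claim is the weak Young inequality \cite[Theorem 6.36]{Fo}. A continuous cutoff splits $\kappa$ into a continuous kernel, which is compact, and a kernel supported near the diagonal. The latter has small norm on $L^p$ by Schur's test. Under the extra hypothesis it also has small norm from $L^p$ to $L^q$, by the first claim.
\end{proof}

\section{The complex sphere}
\label{sec:3}
\subsection{The kernels and their spectrum}
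For real $a,b<m$ with $a+b<m$ we define
\begin{align*}
\kappa_{a,b}(z,w)=(1-\la z,w\ra)^{-a}(1-\la w,z\ra)^{-b},\qquad
K_{a,b}f(z)=\int_\mS\kappa_{a,b}(z,w)f(w)\,d\sigma(w).
\end{align*}
The kernel is Hermitian. The following formula is known from the theory of intertwining operators, see \cite{BOO,Gr}. Fischer duality gives a short derivation.

\begin{lemma}
\label{spectrum}
The operator $K_{a,b}$ acts on $\cH_{j,k}$ as multiplication by
\begin{align*}
\lambda_{j,k}(a,b)=\frac{\Gamma(m)\Gamma(m-a-b)\,(a)_j(b)_k}{\Gamma(m-b+j)\Gamma(m-a+k)}.
\end{align*}
\end{lemma}
\begin{proof}
Write $\tau=\la z,w\ra$ and let $0<t<1$. We expand $(1-t\tau)^{-a}(1-t\bar\tau)^{-b}$ by the binomial series and apply Lemma \ref{moments}. On $\cH_{j,k}$ this kernel has the eigenvalue
\begin{align*}
\sum_{\ell\geq0}\frac{(a)_{j+\ell}(b)_{k+\ell}}{\ell!\,(m)_{j+k+\ell}}\,t^{j+k+2\ell}
=\frac{(a)_j(b)_k}{(m)_{j+k}}\,t^{j+k}\,{}_2F_1(a+j,b+k;m+j+k;t^2).
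\end{align*}
Since $\frac12|1-\tau|\leq|1-t\tau|\leq2$, dominated convergence allows us to let $t\to1$. Gauss's summation formula gives the result.
\end{proof}

From now on we assume
\begin{align}
\label{range}
a\geq0,\qquad b\geq0,\qquad0<a+b<m,
\end{align}
and we abbreviate
\begin{align*}
A=m-b,\qquad B=m-a,\qquad d=m-a-b,\qquad p=\frac{2m}{A+B},\qquad q=\frac{2m}{a+b}.
\end{align*}
Thus $1<p<2$ and $1/p+1/q=1$. We write $K=K_{a,b}$. Its eigenvalues are
\begin{align}
\label{eigen}
\lambda_{j,k}=c_{a,b}\,\frac{(a)_j(b)_k}{(A)_j(B)_k}\geq0,\qquad
c_{a,b}=\frac{\Gamma(m)\Gamma(m-a-b)}{\Gamma(m-a)\Gamma(m-b)}.
\end{align}

\begin{lemma}
\label{cov}
For $\zeta\in\mB$, the map $U_\zeta f=J_\zeta^A\,\bar J_\zeta^B\,(f\circ\gamma_\zeta)$ is an involution that preserves $\|f\|_p$ and $\la f,Kf\ra_\mS$.
\end{lemma}
\begin{proof}
It is an involution because $J_\zeta\circ\gamma_\zeta=1/J_\zeta$. It preserves the norm because $(A+B)p=2m$. By (\ref{mobius}), with $J=J_\zeta$,
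\begin{align*}
\kappa_{a,b}(z,w)=J(z)^a\bar J(z)^b\,\kappa_{a,b}(\gamma_\zeta z,\gamma_\zeta w)\,\bar J(w)^aJ(w)^b.
\end{align*}
As $A+b=B+a=m$, the factors in $\la U_\zeta f,KU_\zeta f\ra_\mS$ combine to the two Jacobians $|J(z)|^{2m}|J(w)|^{2m}$.
\end{proof}

We now let the two halves of the vector variable act on both sides of the kernel. Since $\sum_l\bar z_lw_l=1-(1-\la w,z\ra)$, and likewise for the conjugate, each half lowers one exponent:
\begin{align}
\label{halves}
\sum_{l=1}^m\bar z_l\,K\,z_l=K-K_{a,b-1},\qquad\sum_{l=1}^mz_l\,K\,\bar z_l=K-K_{a-1,b}.
\end{align}
Here $z_l$ and $\bar z_l$ are multiplication operators. The combination that we need is
\begin{align*}
R=(A+B)K-\frac1d\big(A^2K_{a,b-1}+B^2K_{a-1,b}\big).
\end{align*}

\begin{lemma}
\label{positive}
The eigenvalue $r_{j,k}$ of $R$ on $\cH_{j,k}$ satisfies
\begin{align*}
r_{j,k}\geq\Big(\frac{Aj}{A+j}+\frac{Bk}{B+k}\Big)\lambda_{j,k}.
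\end{align*}
\end{lemma}
\begin{proof}
Lemma \ref{spectrum} gives
\begin{align*}
\frac{\lambda_{j,k}(a,b-1)}d=\frac{c_{a,b}\,(a)_j(b-1)_k}{(A)_j(B)_k\,(A+j)},\qquad
\frac{\lambda_{j,k}(a-1,b)}d=\frac{c_{a,b}\,(a-1)_j(b)_k}{(A)_j(B)_k\,(B+k)}.
\end{align*}
For $x\geq0$ we have $(x-1)_j\leq(x)_j$. This is an equality for $j=0$, and for $j\geq1$ the difference is $j\,(x)_{j-1}\geq0$. Hence the two quantities above are at most $\lambda_{j,k}/(A+j)$ and $\lambda_{j,k}/(B+k)$, and
\begin{align*}
r_{j,k}\geq\Big(A+B-\frac{A^2}{A+j}-\frac{B^2}{B+k}\Big)\lambda_{j,k},
\end{align*}
which is the claim.
\end{proof}

Both $K$ and $R$ are bounded from $L^p$ to $L^q$ by Lemma \ref{young}. The Poisson integrals $\sum t^{j+k}f_{j,k}$ of $f\in L^p$ tend to $f$ in $L^p$ as $t\to1$. By monotone convergence we therefore have, for all $f\in L^p$,
\begin{align}
\label{parseval}
\la f,Kf\ra_\mS=\sum_{j,k}\lambda_{j,k}\|f_{j,k}\|_2^2,\qquad
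\la f,Rf\ra_\mS=\sum_{j,k}r_{j,k}\|f_{j,k}\|_2^2.
\end{align}

\subsection{The sharp inequality}
Let $\Lambda=\sup\{\la f,Kf\ra_\mS:\|f\|_p=1\}$, which is finite and positive. A function of norm one attaining $\Lambda$ is called a maximizer. We say that $f$ is balanced if $\int_\mS z\,|f(z)|^pd\sigma(z)=0$. A change of variables gives
\begin{align*}
\int_\mS z\,|U_\zeta f|^pd\sigma=\int_\mS\gamma_\zeta(z)\,|f|^pd\sigma,
\end{align*}
so by Lemma \ref{hersch} every $f$ can be balanced by some $U_\zeta$.

As $K$ is nonnegative, the Cauchy--Schwarz inequality gives $\|Kf\|_q\leq\Lambda\|f\|_p$. A maximizer therefore yields equality in H\"older's inequality for $\la f,Kf\ra_\mS$, which means that
\begin{align}
\label{EL}
Kf=\Lambda|f|^{p-2}f,\qquad\text{or equivalently}\qquad f=\Lambda^{1-q}|Kf|^{q-2}Kf.
\end{align}
Existence follows from a concentration-compactness argument in the manner of \cite{Lions}.

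\begin{lemma}
\label{exist}
A maximizer exists.
\end{lemma}
\begin{proof}
Take balanced functions $f_\nu$ of norm one with $\la f_\nu,Kf_\nu\ra_\mS\to\Lambda$, and put $u_\nu=Kf_\nu$. Then $\|u_\nu\|_q\to\Lambda$. Passing to a subsequence, we may assume that $f_\nu\rightharpoonup f$ in $L^p$ and, by Lemma \ref{young}, that $u_\nu\to Kf$ almost everywhere.

The functions $g_\nu=\Lambda^{1-q}|u_\nu|^{q-2}u_\nu$ satisfy $\|g_\nu\|_p\to1$ and $\la f_\nu+g_\nu,u_\nu\ra_\mS\to2\Lambda$. Hence $\|f_\nu+g_\nu\|_p\to2$, and uniform convexity gives $\|f_\nu-g_\nu\|_p\to0$. So $g_\nu\rightharpoonup f$. Since $g_\nu$ also converges almost everywhere, $f$ satisfies (\ref{EL}). Consequently
\begin{align*}
\Lambda\|f\|_p^p=\la f,Kf\ra_\mS\leq\Lambda\|f\|_p^2.
\end{align*}
Because $\|f\|_p\leq1$ and $p<2$, either $f$ is a maximizer or $f=0$.

Suppose that $f=0$. Along a further subsequence, $|f_\nu|^p\sigma$ converges weakly to a probability measure $\mu$ with $\int z\,d\mu=0$. For a real continuous function $\chi$ we have
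\begin{align*}
\re\la\chi^2f_\nu,u_\nu\ra_\mS-\la\chi f_\nu,K\chi f_\nu\ra_\mS
=\frac12\iint(\chi(z)-\chi(w))^2\kappa_{a,b}(z,w)f_\nu(z)^\dagger f_\nu(w)\,d\sigma\,d\sigma.
\end{align*}
The right-hand side tends to zero by the third part of Lemma \ref{young}. Moreover
\begin{align*}
\la\chi^2f_\nu,u_\nu\ra_\mS=\Lambda\int\chi^2|g_\nu|^pd\sigma+o(1)\longrightarrow\Lambda\int\chi^2d\mu.
\end{align*}
Since $\la\chi f_\nu,K\chi f_\nu\ra_\mS\leq\Lambda\|\chi f_\nu\|_p^2$, it follows that $\|\chi\|_{L^2(\mu)}\leq\|\chi\|_{L^p(\mu)}$. As $p<2$, this forces $|\chi|$ to be constant on the support of $\mu$, for every $\chi$. Thus $\mu$ is a point mass on $\mS$, contradicting $\int z\,d\mu=0$.
\end{proof}

The next lemma is where the Hermitian splitting enters. The weights $A$ and $B$ are those of the infinitesimal action of $U_\zeta$ on the constants.

\begin{lemma}
\label{second}
Every balanced maximizer satisfies $\la f,Rf\ra_\mS\leq0$.
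\end{lemma}
\begin{proof}
Put $\rho=|f|^p$, and let $\varphi$ be a bounded complex function with $\int\varphi\rho\,d\sigma=0$. For small real $\varepsilon$,
\begin{align*}
\|(1+\varepsilon\varphi)f\|_p^2=1+\varepsilon^2\int\big(|\varphi|^2-(2-p)(\re\varphi)^2\big)\rho\,d\sigma+O(\varepsilon^3).
\end{align*}
By (\ref{EL}) we have $\la\varphi f,Kf\ra_\mS=0$. Maximality therefore gives
\begin{align}
\label{hess}
\la\varphi f,K\varphi f\ra_\mS\leq\Lambda\int\big(|\varphi|^2-(2-p)(\re\varphi)^2\big)\rho\,d\sigma.
\end{align}
Since $f$ is balanced, we may apply this to the $2m$ functions
\begin{align*}
\varphi_l=Az_l+B\bar z_l,\qquad\psi_l=i(Az_l-B\bar z_l),\qquad l=1,\dots,m.
\end{align*}
On adding the inequalities, the mixed terms on the left cancel. By (\ref{halves}) the left-hand sides sum to
\begin{align*}
2\sum_l\Big(A^2\la z_lf,Kz_lf\ra_\mS+B^2\la\bar z_lf,K\bar z_lf\ra_\mS\Big)
=2(A^2+B^2)\Lambda-2\big\la f,(A^2K_{a,b-1}+B^2K_{a-1,b})f\big\ra_\mS.
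\end{align*}
For the right-hand sides we use
\begin{align*}
|\varphi_l|^2+|\psi_l|^2=2(A^2+B^2)|z_l|^2,\qquad\re\varphi_l=(A+B)\re z_l,\qquad\re\psi_l=-(A+B)\im z_l,
\end{align*}
together with $2-p=2d/(A+B)$. They sum to $2(A^2+B^2)\Lambda-2d(A+B)\Lambda$. Hence
\begin{align*}
d(A+B)\Lambda\leq\big\la f,(A^2K_{a,b-1}+B^2K_{a-1,b})f\big\ra_\mS,
\end{align*}
and the claim follows from $\Lambda=\la f,Kf\ra_\mS$.
\end{proof}

We arrive at the main result.
\begin{theorem}
\label{main}
Let $a,b\geq0$ with $0<a+b<m$, and let $p=\frac{2m}{2m-a-b}$. For every $f\in L^p(\mS;E)$,
\begin{align*}
\iint\frac{f(z)^\dagger f(w)}{(1-\la z,w\ra)^a(1-\la w,z\ra)^b}\,d\sigma(z)\,d\sigma(w)
\leq\frac{\Gamma(m)\Gamma(m-a-b)}{\Gamma(m-a)\Gamma(m-b)}\,\|f\|_p^2.
\end{align*}
Equality holds if and only if, for some $\zeta\in\mB$ and $e\in E$,
\begin{align*}
f(z)=(1-\la z,\zeta\ra)^{b-m}(1-\la\zeta,z\ra)^{a-m}\,e.
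\end{align*}
\end{theorem}
\begin{proof}
By Lemma \ref{exist} there are maximizers. Let $f$ be any of them, and choose $\zeta$ so that $g=U_\zeta f$ is balanced. By Lemma \ref{cov}, $g$ is a maximizer as well. Lemmas \ref{positive} and \ref{second}, combined with (\ref{parseval}), show that $\lambda_{j,k}\,g_{j,k}=0$ for all $(j,k)\neq(0,0)$. So $Kg$ is constant, and by (\ref{EL}) so is $g$. It follows that $\Lambda=\lambda_{0,0}=c_{a,b}$, and that $f=U_\zeta g$ has the stated form. Conversely, all functions of this form give equality by Lemma \ref{cov}.
\end{proof}

\begin{remark}
Since $K\geq0$, the number $c_{a,b}$ is also the norm of $K$ from $L^p$ to $L^q$. The case $a=b$ is the theorem of Frank and Lieb. For $a\neq b$, taking absolute values and applying their theorem gives the constant $c_{s,s}$ with $s=(a+b)/2$. This is strictly larger than $c_{a,b}$, because $\log\Gamma$ is strictly convex.
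\end{remark}

\subsection{The Sobolev form}
Consider the functions $v\in L^2(\mS;E)$ whose components $v_{j,k}$ vanish whenever $\lambda_{j,k}=0$. This is no restriction if $a,b>0$. For such $v$ put
\begin{align*}
\cE(v)=\sum_{\lambda_{j,k}>0}\frac{(A)_j(B)_k}{(a)_j(b)_k}\,\|v_{j,k}\|_2^2.
\end{align*}

\begin{corollary}
\label{dual}
Under (\ref{range}) one has $\|v\|_q^2\leq\cE(v)$. If $\cE(v)<\infty$, equality holds exactly for $v=(1-\la z,\zeta\ra)^{-a}(1-\la\zeta,z\ra)^{-b}e$ with $\zeta\in\mB$ and $e\in E$.
\end{corollary}
\begin{proof}
For $\|f\|_p=1$ and a polynomial $v$, the Cauchy--Schwarz inequality, (\ref{parseval}) and Theorem \ref{main} give
\begin{align}
\label{chain}
|\la f,v\ra_\mS|^2\leq c_{a,b}^{-1}\la f,Kf\ra_\mS\,\cE(v)\leq\cE(v).
\end{align}
This proves the inequality for polynomials. So if $\cE(v)<\infty$, the expansion of $v$ converges in $L^q$, and (\ref{chain}) remains true.

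Suppose that $\|v\|_q^2=\cE(v)=1$. Then (\ref{chain}) shows that $f=|v|^{q-2}v$ is a maximizer. Hence $f=J_\zeta^A\bar J_\zeta^Be$ with $|e|=1$, and $v=|f|^{p-2}f=J_\zeta^a\bar J_\zeta^be$. Conversely, this $v$ equals $Kf/c_{a,b}$ by (\ref{EL}), so that $\cE(v)=\la f,Kf\ra_\mS/c_{a,b}=1$.
\end{proof}

\begin{remark}
For $b=0$ the corollary concerns holomorphic functions $F=\sum_jF_j$ on $\mB$, with $F_j$ homogeneous of degree $j$. In terms of the Fischer norm $\|\cdot\|_\partial$ it reads
\begin{align*}
\|F\|_{H^{2m/a}(\mB)}^2\leq\sum_{j\geq0}\frac{\|F_j\|_\partial^2}{(a)_j},\qquad0<a<m.
\end{align*}
For integer $m/a$ this goes back to Burbea \cite{Bu}. For $m=1$ it was conjectured in \cite{BOSZ} and proved by Llinares \cite{Ll}. Related contractive inequalities on the ball are derived from an isoperimetric inequality in \cite{Ka}.
\end{remark}

\section{The Heisenberg group}
\label{sec:4}
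\subsection{The Cayley transform}
Let $n\geq1$ and $m=n+1$. The group $\mH^n=\mC^n\times\mR$ carries Lebesgue measure and the product
\begin{align*}
(z,t)(z',t')=(z+z',t+t'+2\im\la z,z'\ra).
\end{align*}
Its left invariant vector fields are $Z_l=\partial_{z_l}+i\bar z_l\partial_t$, their conjugates $\bar Z_l$, and $T=\partial_t$. The only nonzero brackets are $[\bar Z_l,Z_l]=2iT$. For $x=(z,t)$ we put
\begin{align*}
N(x)=|z|^2-it,\qquad h(x)=1+N(x),\qquad\cC(x)=\Big(\frac{2z}h,\frac{2-h}h\Big).
\end{align*}
The Cayley transform $\cC$ maps $\mH^n$ onto $\mS$ minus a point, and (see \cite{BFM,FL})
\begin{align}
\label{jac}
\omega_n\int_\mS f\,d\sigma=\int_{\mH^n}(f\circ\cC)\,|h|^{-2m}dx,\qquad\omega_n=\frac{\pi^{n+1}}{4^nn!}.
\end{align}
Let $y=(z',t')$, $\delta\geq0$ and $h'=h(y)+\delta$. Multiplying out shows that the point $\zeta=(2z'/h',(2-h')/h')$ satisfies
\begin{align}
\label{cayley}
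1-\la\cC(x),\zeta\ra=\frac{2\big(\delta+N(y^{-1}x)\big)}{h(x)\,\overline{h'}}.
\end{align}
For $\delta=0$ we have $\zeta=\cC(y)$, and the pairs $(y,\delta)$ with $\delta>0$ parametrize $\mB$. For $\delta=0$ the principal logarithms in (\ref{cayley}) add up correctly. Indeed, they are continuous on the connected set $\{x\neq y\}$, and all factors are positive for $x=(z,0)$, $y=0$.

\begin{theorem}
\label{HLS}
Assume (\ref{range}). For every $F\in L^p(\mH^n;E)$,
\begin{align*}
\iint\frac{F(x)^\dagger F(y)}{N(y^{-1}x)^a\,\bar N(y^{-1}x)^b}\,dx\,dy
\leq\Big(\frac{\pi^{n+1}}{2^{n-1}n!}\Big)^{\frac{a+b}{n+1}}c_{a,b}\,\|F\|_p^2.
\end{align*}
Equality holds exactly for the left translates of $(\delta+N)^{b-m}(\delta+\bar N)^{a-m}e$, with $\delta>0$ and $e\in E$.
\end{theorem}
\begin{proof}
Write $F=h^{-A}\bar h^{-B}(f\circ\cC)$. By (\ref{jac}) and (\ref{cayley}) we have $\|F\|_p^p=\omega_n\|f\|_p^p$, and the double integral equals $2^{a+b}\omega_n^2\la f,Kf\ra_\mS$. Now apply Theorem \ref{main}, noting that $2-2/p=(a+b)/m$. The extremals are transformed by (\ref{cayley}).
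\end{proof}

\subsection{The Folland--Stein operators}
For the rest of the paper, let $|\alpha|<n$ and
\begin{align*}
a=\frac{n+\alpha}2,\qquad b=\frac{n-\alpha}2,\qquad u_0=h^{-a}\bar h^{-b}.
\end{align*}
Then $A=a+1$, $B=b+1$ and $q=2+2/n$, so that
\begin{align*}
\cE(v)=\frac1{ab}\sum_{j,k}(a+j)(b+k)\|v_{j,k}\|_2^2.
\end{align*}
The commutation relations give
\begin{align}
\label{forms}
\cL_\alpha=-\sum_lZ_l\bar Z_l-2ibT=-\frac an\sum_lZ_l\bar Z_l-\frac bn\sum_l\bar Z_lZ_l.
\end{align}
Let $\dot S^1$ be the completion of $C_c^\infty(\mH^n;E)$ for the norm $(\sum_l\|Z_lu\|_2^2+\|\bar Z_lu\|_2^2)^{1/2}$. By (\ref{forms}), the quadratic form $\la u,\cL_\alpha u\ra$ defines an equivalent norm on $\dot S^1$.

The next lemma is a form of the CR covariance of $\cL_\alpha$, compare \cite{Gr}. Its case $j=k=0$ already appears in the construction of the fundamental solution in \cite{FS}.

\begin{lemma}
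\label{inter}
For $H\in\cH_{j,k}$, the function $G=u_0\,(H\circ\cC)$ satisfies
\begin{align}
\label{eqinter}
\cL_\alpha G=4(a+j)(b+k)\,|h|^{-2}G.
\end{align}
The relation $u=u_0\,(v\circ\cC)$ is a bijection between $\dot S^1$ and $\{v:\cE(v)<\infty\}$, and
\begin{align}
\label{iso}
\la u,\cL_\alpha u\ra=4ab\,\omega_n\,\cE(v),\qquad\|u\|_q^q=\omega_n\|v\|_q^q.
\end{align}
\end{lemma}
\begin{proof}
On functions of $z,\bar z,h,\bar h$, the chain rule gives
\begin{align*}
Z_l=\partial_{z_l}+2\bar z_l\partial_h,\qquad\bar Z_l=\partial_{\bar z_l}+2z_l\partial_{\bar h},\qquad T=i(\partial_{\bar h}-\partial_h).
\end{align*}
Put $\Delta_z=\sum_l\partial_{z_l}\partial_{\bar z_l}$ and $\Theta=\sum_lz_l\partial_{z_l}+h\partial_h$. Using (\ref{forms}) and $2|z|^2=h+\bar h-2$, we obtain
\begin{align*}
-\cL_\alpha=\Delta_z+2\partial_{\bar h}(a+\Theta)+2\partial_h(b+\bar\Theta)-4\partial_h\partial_{\bar h}.
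\end{align*}
We have $G=\mu P$ with $\mu=h^{-a-j}\bar h^{-b-k}$ and $P=H(2z,2-h)$. The bihomogeneity and harmonicity of $H$ become
\begin{align*}
\Theta P=jP+2P_h,\qquad\bar\Theta P=kP+2P_{\bar h},\qquad\Delta_zP+4P_{h\bar h}=0,
\end{align*}
where subscripts denote derivatives. Hence $(a+\Theta)G=2\mu P_h$ and $(b+\bar\Theta)G=2\mu P_{\bar h}$. Therefore
\begin{align*}
-\cL_\alpha G=\mu\Delta_zP+4(\mu P_h)_{\bar h}+4(\mu P_{\bar h})_h-4(\mu P)_{h\bar h}
=\mu(\Delta_zP+4P_{h\bar h})-4\mu_{h\bar h}P,
\end{align*}
which is (\ref{eqinter}).

If $u\in C_c^\infty$, then $v$ is smooth and its expansion converges in $C^2$. Since $|u_0|^2|h|^{-2}=|u_0|^q=|h|^{-2m}$, formula (\ref{iso}) follows from (\ref{eqinter}) and (\ref{jac}). It extends to $\dot S^1$ by Corollary \ref{dual}. Finally, $G=O(|h|^{-n})$, while $Z_lG$ and $\bar Z_lG$ are $O(|h|^{-n-1/2})$. Cutting off at large distances shows that $G\in\dot S^1$. So the image of $\dot S^1$ contains every $\cH_{j,k}$, and it is closed by (\ref{iso}).
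\end{proof}

\begin{theorem}
\label{Sob}
Let $|\alpha|<n$. For every $u\in\dot S^1$,
\begin{align*}
\la u,\cL_\alpha u\ra\geq(n^2-\alpha^2)\,\omega_n^{1/(n+1)}\,\|u\|_{2+2/n}^2.
\end{align*}
Equality holds exactly for the left translates of $(\delta+N)^{-\frac{n+\alpha}2}(\delta+\bar N)^{-\frac{n-\alpha}2}e$, with $\delta>0$ and $e\in E$.
\end{theorem}
\begin{proof}
Combine (\ref{iso}) with Corollary \ref{dual} and use $4ab=n^2-\alpha^2$. The equality cases follow from (\ref{cayley}).
\end{proof}

This proves (\ref{intro}). For comparison, the bound $\cL_\alpha\geq(1-|\alpha|/n)\cL_0$ and the Jerison--Lee inequality only give $n(n-|\alpha|)$ in place of $n^2-\alpha^2$.

To treat forms, let $f_l^\dagger$ be exterior multiplication by $d\bar z_l$ and let $f_l$ be its adjoint, the $d\bar z_l$ being orthonormal. These operators form a Witt basis, and $\beta=\sum_lf_l^\dagger f_l$ counts the degree. The Hermitian Dirac operators of $\mH^n$ are
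\begin{align*}
\cD=\sum_lf_l^\dagger\bar Z_l=\bar\partial_b,\qquad\cD^*=-\sum_lf_lZ_l=\bar\partial_b^*.
\end{align*}
Their anticommutator is the Kohn Laplacian $-\sum_lZ_l\bar Z_l-2i\beta T$. By (\ref{forms}) it equals $\cL_{n-2r}$ on forms of degree $r$. As in \cite{DSW}, the constant below is thus a function of $\beta$.

\begin{corollary}
\label{kohn}
Let $1\leq r\leq n-1$. Every $(0,r)$-form $u\in\dot S^1$ satisfies
\begin{align*}
\|\bar\partial_bu\|_2^2+\|\bar\partial_b^*u\|_2^2\geq4r(n-r)\,\omega_n^{1/(n+1)}\,\|u\|_{2+2/n}^2.
\end{align*}
Equality holds exactly for the left translates of $(\delta+N)^{r-n}(\delta+\bar N)^{-r}e$, with $\delta>0$ and $e$ a constant $(0,r)$-form.
\end{corollary}

\subsection{Travelling waves}
Let $E=\mC$ and denote time by $s$. The function $Q(z,t+\alpha s)$ solves the Schr\"odinger equation $i\partial_su+\cL_0u=|u|^{2/n}u$ if and only if
\begin{align}
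\label{wave}
\cL_\alpha Q=|Q|^{2/n}Q.
\end{align}
A ground state is a nonzero solution in $\dot S^1$ whose energy $\frac12\la Q,\cL_\alpha Q\ra-\frac1q\|Q\|_q^q$ is least among all nonzero solutions.

\begin{theorem}
\label{waves}
Let $|\alpha|<n$. The ground states of (\ref{wave}) are exactly the left translates of
\begin{align*}
e^{i\theta}\big(\delta(n^2-\alpha^2)\big)^{n/2}\,(\delta+|z|^2-it)^{-\frac{n+\alpha}2}(\delta+|z|^2+it)^{-\frac{n-\alpha}2},
\qquad\theta\in\mR,\ \delta>0.
\end{align*}
They are nondegenerate: the solutions in $\dot S^1$ of the linearized equation form a real vector space of dimension $2n+3$, namely the tangent space to this family.
\end{theorem}
\begin{proof}
By (\ref{eqinter}) with $j=k=0$, the function $Q_0=(4ab)^{n/2}u_0$ solves (\ref{wave}). So do its images under phase rotations, translations and dilations, and these are the listed functions. Every nonzero solution satisfies $\la Q,\cL_\alpha Q\ra=\|Q\|_q^q$. Its energy is therefore an increasing function of the quotient $\la Q,\cL_\alpha Q\ra/\|Q\|_q^2$. By Theorem \ref{Sob} this quotient is minimal exactly for multiples of the listed functions, and (\ref{wave}) forces the multiple to have modulus one.

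By symmetry it suffices to linearize at $Q_0$. The linearized equation is
\begin{align*}
\cL_\alpha W=4ab\,|h|^{-2}\Big(W+\frac2n\,Q_0\re\frac W{Q_0}\Big).
\end{align*}
Write $W=u_0\,(v\circ\cC)$ and $\phi=\re v$. By Lemma \ref{inter} the equation becomes
\begin{align}
\label{lin}
d_{j,k}\,v_{j,k}=\frac{2ab}n\,\phi_{j,k},\qquad d_{j,k}=bj+ak+jk.
\end{align}
For $(j,k)=(0,0)$ this says that $v_{0,0}$ is purely imaginary. Now let $j\geq k$ and $j\geq1$. Since $\phi_{j,k}=\frac12(v_{j,k}+\overline{v_{k,j}})$ and $\phi_{k,j}=\overline{\phi_{j,k}}$, we get
\begin{align*}
\phi_{j,k}=\frac{ab}n\Big(\frac1{d_{j,k}}+\frac1{d_{k,j}}\Big)\phi_{j,k}.
\end{align*}
We have $d_{j,k}\geq bj$ and $d_{k,j}\geq aj$, with strict inequalities if $k\geq1$. As $a+b=n$, the factor on the right is less than $1$ unless $(j,k)=(1,0)$, where it equals $1$. Thus the solutions of (\ref{lin}) are
\begin{align*}
v(z)=i\theta+a\la z,\zeta\ra+b\la\zeta,z\ra,\qquad\theta\in\mR,\ \zeta\in\mC^{n+1}.
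\end{align*}
On the sphere the ground states correspond to $(4ab)^{n/2}e^{i\theta}J_\zeta^a\bar J_\zeta^b$. The functions $v$ above form the tangent space to this family at $\theta=0$, $\zeta=0$.
\end{proof}

\begin{remark}
For $n=1$, equation (\ref{wave}) is the cubic equation studied in \cite{Ga}. The ground states that are radial in $z$ are those translated in $t$ only, so they are unique up to phase, dilation and $t$-translation for every $\alpha\in(-1,1)$. In the normalization of \cite{Ga} the profile is $Q_0/\sqrt{1-\alpha}$. As $\alpha\to1$ it tends to $i\sqrt2/(t+i|z|^2+i)$, the limiting profile found there.
\end{remark}

\begin{table}[h]
\centering
\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|c|}
\hline
&parameters&best constant&reference\\
\hline\hline
sub-Laplacian&$a=b=n/2$&$n^2\,\omega_n^{1/(n+1)}$&\cite{JL}\\
\hline
positive kernel on $\mS$&$a=b$&$c_{a,a}$&\cite{FL}\\
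\hline
complex kernel on $\mS$&$a,b\geq0$, $0<a+b<m$&$c_{a,b}$&Theorem \ref{main}\\
\hline
$\cL_\alpha$, $|\alpha|<n$&$a=\frac{n+\alpha}2$, $b=\frac{n-\alpha}2$&$(n^2-\alpha^2)\,\omega_n^{1/(n+1)}$&Theorem \ref{Sob}\\
\hline
Kohn Laplacian, degree $r$&$a=n-r$, $b=r$&$4r(n-r)\,\omega_n^{1/(n+1)}$&Corollary \ref{kohn}\\
\hline
\end{tabular}
\caption{best constants in the different cases}
\label{table}
\end{table}

\end{document}
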